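\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{mathrsfs}
\usepackage[citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\BB}{\mathbb{B}}

\begin{document}

\title[Infinite Reduced Words And Hecke $C^*$-Algebras]{Infinite Reduced Words, Simplicity And Strict Comparison of Hecke $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
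Let $W$ be an irreducible Coxeter group of finite rank which is neither finite nor affine. In this paper, we find two mutually orthogonal half-spaces in $W$ and use them to average the Hecke algebra over a tree of infinite reduced words. We deduce firstly that, for every positive multi-parameter, the reduced Hecke $C^*$-algebra of $W$ has a simple ideal of finite codimension with a unique tracial state. Secondly, the algebra itself is simple if and only if it has a unique tracial state, if and only if a weighted growth rate of $W$ exceeds one. This settles the simplicity problem for Hecke $C^*$-algebras in finite rank. Thirdly, whenever the algebra is simple it is selfless, so that it has strict comparison and stable rank one.
\end{abstract}

\maketitle

\section*{Introduction}

The Iwahori-Hecke algebra of a Coxeter system $(W,S)$ is a deformation of the group algebra of $W$ which depends on a family $q=(q_s)_{s\in S}$ of positive numbers. It acts on $\ell^2(W)$, and its norm closure $C^*_{r,q}(W)$ is the \emph{(reduced) Hecke $C^*$-algebra}. For $q=1$ this is the reduced group $C^*$-algebra. Other parameters occur in the representation theory of groups acting on buildings and in weighted $L^2$-cohomology. See \cite{Davis} Chapters 18--20. For finite and affine $W$ all irreducible representations of $C^*_{r,q}(W)$ are finite dimensional. We call the other irreducible Coxeter groups of finite rank \emph{indefinite}. For them the first questions are whether $C^*_{r,q}(W)$ is simple and what its traces are.

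For $q=1$ the algebra of an indefinite group is simple and has a unique tracial state, see \cite{Fendler} and the references in \cite{KlisseBoundary}. For free products of abelian Coxeter groups, the ideals and traces are given for all $q$ by the work of Dykema \cite{Dykema}. Caspers, Klisse and Larsen \cite{CKL} proved simplicity and uniqueness of the trace for right-angled groups in certain ranges of parameters, and they raised the simplicity problem (\cite{CKL} Question 5.13). The closest result to ours is due to Klisse \cite{KlisseSimple}, who found all parameters for which a right-angled Hecke $C^*$-algebra is simple. His criterion involves the growth series of $W$, as do the results of Garncarek \cite{Garncarek} and of Raum and Skalski \cite{RS} on the von Neumann algebras of right-angled groups. These results use the graph product structure of right-angled groups. A general Coxeter group has no such structure, and all of its proper parabolic subgroups may be finite. Strict comparison is a finer property than simplicity. It was established only recently for large classes of reduced group $C^*$-algebras, in \cite{AGKP} and \cite{Ozawa}, through Robert's notion of selflessness \cite{Robert}.

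In this paper we treat all indefinite groups and all parameters. Inverting some of the $q_s$ does not change the algebra, so suppose that $q_s\leq 1$ for all $s$. Write $q_w=q_{s_1}\cdots q_{s_n}$ for a reduced expression $w=s_1\cdots s_n$ and put
$$\omega(q)=\limsup_{n\to\infty}\Big(\sum_{\ell(w)=n}q_w\Big)^{1/n}.$$
We prove the following three statements.

(1) The algebra $C^*_{r,q}(W)$ is simple if and only if it has a unique tracial state, if and only if $\omega(q)>1$ (Theorem \ref{thm:simple}). This decides simplicity and uniqueness of the trace for every Coxeter system of finite rank (Corollary \ref{cor:reducible}).

(2) For every $q$, the algebra has a simple ideal of finite codimension. It has finitely many closed ideals, and its extremal tracial states are one trace coming from this ideal and the normalized characters of finitely many finite dimensional representations (Theorem \ref{thm:structure}).

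(3) If $\omega(q)>1$, the algebra is selfless. Hence it has strict comparison and stable rank one (Theorem \ref{thm:selfless}).

We borrow some terminology from the work of Wang \cite{Wang}. He studies finite and infinite reduced words through their biclosed inversion sets, and in particular through the relation of \emph{orthogonality}, which means that two inversion sets are disjoint. He also uses Edgar's universal reflection subgroups \cite{Edgar} to show that an indefinite group, unlike an affine one, has infinitely many maximal infinite reduced words. Orthogonality is relevant to Hecke algebras because the basis element $T_x$ acts as the undeformed translation by $x$ on all elements orthogonal to $x^{-1}$. Using the same reflection subgroups, we show that an indefinite group contains two entire half-spaces which are orthogonal to each other. The Hecke operators then obey exact ping-pong identities, however far $q$ is from $1$.

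In section \ref{sec:words}, we construct the orthogonal half-spaces and a tree of infinite reduced words. We also prove two covering lemmas for the weak order.

In section \ref{sec:average}, we average over the tree. This is a version of the method of Powers \cite{Powers} in which the averaging operators are not unitary. The averages converge to multiples of one positive element, which generates a simple ideal $\cJ$.

In section \ref{sec:simple}, we bound the growth of the representations which vanish on $\cJ$, and we deduce (1).

In section \ref{sec:quotient}, we prove that $\cJ$ has finite codimension, by an argument modelled on the deduction of Liouville's theorem from Harnack's inequality. This gives (2).

In section \ref{sec:selfless}, we combine the tree with a criterion of Ozawa \cite{Ozawa} to obtain (3).

\section{Preliminaries}\label{sec:prelim}

Let $(W,S)$ be a Coxeter system with $S$ finite and non-empty, with length function $\ell$ and identity element $e$. Let $V$ be its standard reflection representation, with invariant form $(\cdot,\cdot)$, radical $V^\perp$, simple roots $\alpha_s$ and root system $\Phi=\Phi^+\uplus\Phi^-$. Roots satisfy $(\alpha,\alpha)=1$, and $s_\alpha$ is the reflection in $\alpha$. See \cite{Hum} Chapter 5 and \cite{BB} Chapters 3 and 4.

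For $w\in W$ let $\Phi_w=\{\alpha\in\Phi^+\mid w^{-1}\alpha\in\Phi^-\}$. This \emph{inversion set} is \emph{biclosed}: a root which is a nonnegative combination of two roots of $\Phi_w$ lies in $\Phi_w$, and the same holds for $\Phi^+\backslash\Phi_w$. The \emph{weak order} is given by $x\leq y$ if $\Phi_x\subset\Phi_y$. As in \cite{Wang}, we call $x$ and $y$ \emph{orthogonal} and write $x\perp y$ if $\Phi_x\cap\Phi_y=\emptyset$. The word metric satisfies
\begin{equation}\label{eq:distance}
d(x,y)=\ell(x^{-1}y)=\ell(x)+\ell(y)-2|\Phi_x\cap\Phi_y|.
\end{equation}
If $x^{-1}\perp y$, then $\ell(xy)=\ell(x)+\ell(y)$ and $\Phi_{xy}=\Phi_x\uplus x\Phi_y$. We put
$$U_x=\{y\in W\mid y\geq x\}=x\{v\in W\mid v\perp x^{-1}\}.$$
A set $U\subset W$ is an \emph{upper set} if $U_x\subset U$ for all $x\in U$. For any $R\subset W$ we write $R^c=W\backslash R$ and
$$\partial R=\{x\in R\mid xs\notin R\text{ for some }s\in S\}.$$

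The \emph{half-space} of a root $\alpha\in\Phi$ is $H_\alpha=\{y\in W\mid y^{-1}\alpha\in\Phi^-\}$. One has $wH_\alpha=H_{w\alpha}$ and $H_\alpha^c=H_{-\alpha}=s_\alpha H_\alpha$. The half-spaces which do not contain $e$ are the sets $H_\alpha=\{y\mid\alpha\in\Phi_y\}$ with $\alpha\in\Phi^+$, and they are upper sets. Only finitely many half-spaces separate two given elements. So a strictly decreasing sequence of half-spaces has empty intersection, and a strictly increasing one has union $W$.

A root $\alpha$ \emph{cuts} a subset of $W$ if this subset meets both $H_\alpha$ and $H_{-\alpha}$. Half-spaces are convex in the Cayley graph. Hence a half-space $K$ which is cut by $\alpha$ contains an edge $\{y,s_\alpha y\}$, and then $s_\alpha K\cap K\neq\emptyset$.

We need the following known results.

\begin{theorem}\label{thm:known}
(1) Let $\alpha,\beta\in\Phi$. One of $H_\alpha,H_\beta$ contains the other if and only if $(\alpha,\beta)\geq1$.

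(2) There are only finitely many sets of the form $x^{-1}U_x$ with $x\in W$.

(3) The group $W$ is discrete in $GL(V)$. If $W$ is indefinite, then the form is not positive semidefinite, and every proper $W$-invariant subspace of $V$ lies in $V^\perp$.

(4) If $W$ is indefinite, there are $\beta_1,\beta_2,\beta_3\in\Phi^+$ with $(\beta_i,\beta_j)\leq-1$ for $i\neq j$.
\end{theorem}

Parts (1) and (2) come from \cite{BH}, see also \cite{BB} Chapter 4. Part (1) is usually stated for positive roots. The general case follows because, unless $\beta=-\alpha$, some element of $W$ gives the two roots the same sign. Part (3) is in \cite{Hum} Sections 6.2--6.5. For (4), take the canonical simple roots of a universal reflection subgroup of rank three, which exists by \cite{Edgar}. By (1), the half-spaces $H_{\beta_i}$ are pairwise disjoint.

\begin{lemma}\label{lem:proper}
Let $W$ be indefinite. There is $v_0\in V$ such that every set of roots on which $(v_0,\cdot)$ is bounded is finite.
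\end{lemma}

\begin{proof}
The least eigenvalue of the Gram matrix of the simple roots is negative. By the Perron-Frobenius theorem it has an eigenvector $v_0$ with positive coordinates. Then $(v_0,\alpha_s)<0$ for all $s$. The coordinates of a root have one sign, so a set of roots on which $(v_0,\cdot)$ is bounded is bounded in $V$. The corresponding reflections lie in a compact subset of $GL(V)$, and $W$ is discrete.
\end{proof}

Now let $q_s>0$ for $s\in S$, with $q_s=q_{s'}$ whenever $s$ and $s'$ are conjugate. Put $p_s=q_s^{1/2}-q_s^{-1/2}$. The \emph{Hecke algebra} $\cH$ is the complex $*$-algebra with basis $(T_w)_{w\in W}$ in which $T_w^*=T_{w^{-1}}$ and
$$T_sT_w=\begin{cases}T_{sw}&\text{if }\ell(sw)>\ell(w),\\ T_{sw}+p_sT_w&\text{if }\ell(sw)<\ell(w).\end{cases}$$
Taking adjoints gives the same rule on the right. Note that $T_s^{-1}=T_s-p_s$.

Let $(\delta_w)$ be the standard basis of $\ell^2(W)$, let $\lambda$ be the left regular representation, and let $P_R$ be the projection onto $\ell^2(R)$ for $R\subset W$. We regard $\cH$ as an algebra of operators on $\ell^2(W)$ by
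$$T_s=\lambda_s+p_sP_{H_{\alpha_s}},$$
so that $T_w\delta_e=\delta_w$. Its norm closure is $\cA=C^*_{r,q}(W)$. The state $\tau(a)=\langle a\delta_e,\delta_e\rangle$ is a faithful trace on $\cA$. See \cite{Davis} Chapter 19 and \cite{CKL}.

Let $\varepsilon:W\to\{\pm1\}$ be a homomorphism. Conjugation by the unitary $\delta_w\mapsto\varepsilon(w)\delta_w$ identifies $(\cA,\tau)$ with the algebra and trace for the parameters $q_s^{\varepsilon(s)}$. \emph{We therefore assume that $q_s\leq1$ for all $s$.} The eigenvalues of $T_s$ are $q_s^{1/2}$ and $-q_s^{-1/2}$, and $T_{xs}=T_xT_s^{\pm1}$. It follows that
\begin{equation}\label{eq:compare}
T_xT_x^*\geq q_x,\qquad T_yT_y^*\leq(\min_sq_s)^{-d(x,y)}\,T_xT_x^*.
\end{equation}

Let $\mathscr U$ be the Boolean algebra of subsets of $W$ generated by the half-spaces. It contains the finite sets, since $\{e\}=\bigcap_sH_{-\alpha_s}$. Let $\cD$ be the linear span of the $P_R$ with $R\in\mathscr U$, and let $\cC=\bigoplus_{w\in W}\cD\lambda_w$. This is a $*$-algebra of operators which contains $\cH$. The idea of studying $\cA$ inside the closure of $\cC$ is due to Klisse \cite{KlisseBoundary}, \cite{KlisseSimple}.

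\begin{lemma}\label{lem:hecke}
(a) If $x^{-1}\perp y$ for all $y\in R$, then $T_xP_R=\lambda_xP_R$ and $T_xP_RT_x^*=P_{xR}$.

(b) If $\langle T_w\delta_y,\delta_z\rangle\neq0$ and $z\neq wy$, then $|\Phi_w\cap\Phi_z|+|\Phi_{w^{-1}}\cap\Phi_y|>\ell(w)$.

(c) One has $\cC=\bigoplus_{w\in W}\cD T_w$.

(d) For each $a\in\cC$ there is a finite set $E(a)\subset W\backslash\{e\}$ with the following properties for all half-spaces $K,K'$. If $uK\cap K=\emptyset$ for all $u\in E(a)$, then $P_KaP_K\in\mathbb CP_K$. If $uK\cap K'=\emptyset$ for all $u\in E(a)\cup\{e\}$, then $P_{K'}aP_K=0$.
\end{lemma}

\begin{proof}
(a) This holds because $T_xT_y=T_{xy}$ when $x^{-1}\perp y$.

(b) The element $T_z$ occurs in $T_wT_y$. Multiplying $T_w$ by the letters of a reduced expression of $y$ one at a time, we see that $w^{-1}z$ is the product of a subword of this expression. The subword is proper, so $\ell(w^{-1}z)<\ell(y)$. The same argument for $T_w^*$ gives $\ell(wy)<\ell(z)$. Add these two inequalities and use \eqref{eq:distance}.

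(c) By induction on the length, $T_w\in\lambda_w+\sum_{\ell(u)<\ell(w)}\cD\lambda_u$.

(d) Write $a=\sum_uf_u\lambda_u$ with $f_u\in\cD$. Choose a finite set $\Xi$ of roots such that $f_e$ is a polynomial in the $P_{H_\alpha}$, $\alpha\in\Xi$. Let $E(a)$ consist of the $u\neq e$ with $f_u\neq0$ and of the $s_\alpha$ with $\alpha\in\Xi$. We have $P_{K'}f_u\lambda_uP_K=0$ when $uK\cap K'=\emptyset$. If $s_\alpha K\cap K=\emptyset$ for all $\alpha\in\Xi$, then no root of $\Xi$ cuts $K$, and so $f_eP_K\in\mathbb CP_K$.
\end{proof}

From now on $W$ is indefinite unless the contrary is stated. Representations are unital $*$-representations on Hilbert spaces, and $\BB(\cE)$ is the algebra of bounded operators on $\cE$.

\section{Orthogonal Half-Spaces And Infinite Reduced Words}\label{sec:words}

We begin with some facts on half-spaces. Lemmas \ref{lem:halfspaces} and \ref{lem:pinning} are close to known results on strongly separated hyperplanes and topologically free boundary actions, see \cite{CS}, \cite{CH} and \cite{MWY}. We prove the forms that we need directly from the root system.

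\begin{lemma}\label{lem:connected}
Join two roots $\alpha,\beta$ by an edge when $(\alpha,\beta)\geq1$. The resulting graph on $\Phi$ is connected.
\end{lemma}

\begin{proof}
Take $\beta_1,\beta_2,\beta_3$ as in Theorem \ref{thm:known} (4), and let $\Phi'$ be the component of $\beta_1$. The path $\beta_1,-\beta_2,\beta_3,-\beta_1$ shows that $\Phi'=-\Phi'$. Suppose that $\alpha\in\Phi\backslash\Phi'$. Then $|(\alpha,\gamma)|<1$ for all $\gamma\in\Phi'$.

Let $\gamma_0,\gamma_1\in\Phi'$ satisfy $c=(\gamma_0,\gamma_1)\geq1$. The recursion
$$\gamma_{n+1}=2c\gamma_n-\gamma_{n-1}=-s_{\gamma_n}\gamma_{n-1}$$
defines roots $\gamma_n$ for $n\in\mathbb Z$ with $(\gamma_n,\gamma_{n+1})=c$. They lie in $\Phi'$. So $(\alpha,\gamma_n)$ is a bounded two-sided solution of the same linear recursion, and it is constant because $c\geq1$. Thus $(\alpha,\cdot)$ is constant on $\Phi'$. It is zero there since $\Phi'=-\Phi'$.

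We have shown that $\Phi'$ is perpendicular to $\Phi\backslash\Phi'$. By irreducibility one of these sets contains all simple roots, and then the other is empty.
\end{proof}

\begin{lemma}\label{lem:halfspaces}
Let $K$ be a half-space.

(a) Every half-space has a $W$-translate contained in $K$.

(b) The set $K$ contains two disjoint half-spaces.

(c) If $v\in V\backslash V^\perp$, then $(v,\cdot)$ is unbounded on $\{\gamma\in\Phi\mid H_\gamma\subset K\}$.

(d) Given finitely many roots, $K$ contains a half-space which none of them cuts.

(e) There is a half-space $K'\subset K$ such that no root cuts both $K'$ and $K^c$.
\end{lemma}

\begin{proof}
(a) Write $\alpha\preceq\beta$ if $wH_\alpha\subset H_\beta$ for some $w$. This relation is transitive, and $\alpha\preceq-\alpha$ for all $\alpha$. If $H_\alpha\subset H_\beta$, then $\alpha\preceq\beta$ and also $\beta\preceq-\beta\preceq-\alpha\preceq\alpha$. Now use Lemma \ref{lem:connected}.

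(b) This is true for $H_{-\beta_3}\supset H_{\beta_1}\uplus H_{\beta_2}$, so it follows from (a).

(c) Let $V_\beta$ be the space of those $v$ for which $(v,\cdot)$ is bounded on $\{\gamma\mid H_\gamma\subset H_\beta\}$. We have $wV_\beta=V_{w\beta}$, and $H_\alpha\subset H_\beta$ implies $V_\beta\subset V_\alpha$. By (a) all these spaces have the same dimension. By Lemma \ref{lem:connected} they are then all equal, hence $W$-invariant. By (b) every half-space contains infinitely many half-spaces, so the vector $v_0$ of Lemma \ref{lem:proper} is not in $V_\beta$. Therefore $V_\beta\subset V^\perp$.

(d) It suffices to treat one root $\alpha$. By (c), after a change of the sign of $\alpha$ there is $H_\gamma\subset K$ with $(\alpha,\gamma)\geq1$. Take the smaller of $H_\alpha$ and $H_\gamma$.

(e) Using (c) repeatedly, choose $K\supset H_{\gamma_1}\supset\cdots\supset H_{\gamma_r}$ such that the $\gamma_i$ span $V$ modulo $V^\perp$. A root $\alpha$ which cuts both $H_{\gamma_r}$ and $K^c$ cuts both $H_{\gamma_i}$ and $H_{-\gamma_i}$. So $|(\alpha,\gamma_i)|<1$ for all $i$. Hence $(v_0,\cdot)$ is bounded on the set of these roots, and there are only finitely many of them. Apply (d) to these roots and $H_{\gamma_r}$.
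\end{proof}

\begin{proposition}\label{prop:cone}
For every $x\in W$, the set $U_x$ contains a half-space.
\end{proposition}

\begin{proof}
We use induction on $\ell(x)$, the case $x=e$ being clear. Let $x=sx'$ with $\ell(x)=\ell(x')+1$, so that $\Phi_x=\{\alpha_s\}\uplus s\Phi_{x'}$. By induction and Lemma \ref{lem:halfspaces} (d), there is a half-space $K\subset U_{x'}$ which is not cut by $\alpha_s$. If $K\subset H_{-\alpha_s}$, then $\Phi_{sy}=\{\alpha_s\}\uplus s\Phi_y\supset\Phi_x$ for all $y\in K$. So $sK\subset U_x$.

Suppose that $K\subset H_{\alpha_s}$. We claim that $K\subset U_x$. Let $y\in K$ and $\beta\in\Phi_{x'}$, and write $s\beta=\beta+c\alpha_s$. Both $\alpha_s$ and $\beta$ lie in $\Phi_y$. If $c\geq0$, then $s\beta\in\Phi_y$ because $\Phi_y$ is biclosed. If $c<0$, then $\beta=s\beta+|c|\alpha_s$. Since $\alpha_s\notin\Phi_{x'}$ and $\Phi_{x'}$ is biclosed, we get $s\beta\in\Phi_{x'}\subset\Phi_y$. Thus $\Phi_x\subset\Phi_y$.
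\end{proof}

\begin{theorem}\label{thm:orthogonal}
There are disjoint half-spaces $A$ and $B$, neither containing $e$, such that $a\perp b$ for all $a\in A$ and $b\in B$.
\end{theorem}

\begin{proof}
Take $\beta\in\Phi^+$. Choose a half-space $A\subset H_\beta$ such that no root cuts both $A$ and $H_{-\beta}$, and fix $x\in A$. The set $\{y\mid y\perp x\}=xU_{x^{-1}}$ contains a half-space $B$ by Proposition \ref{prop:cone}. By Lemma \ref{lem:halfspaces} (b) we may assume that $e\notin B$. Since $\beta\in\Phi_x$, we have $B\subset H_{-\beta}$.

Suppose that $\alpha\in\Phi_a\cap\Phi_b$ with $a\in A$ and $b\in B$. Then $\alpha\notin\Phi_x$. So $\alpha$ separates $a$ from $x$ and cuts $A$. It also separates $b$ from $e$ and cuts $H_{-\beta}$. This is a contradiction.
\end{proof}

We fix $A$ and $B$ for the rest of the paper.

\begin{definition}
Let $\Sigma=\{g\in W\mid gA^c\subset B\}=\{g\in W\mid g^{-1}B^c\subset A\}$. Let $\Sigma^2$ be the set of products of two elements of $\Sigma$.
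\end{definition}

For $g\in\Sigma$ we have $g\in B$, $g^{-1}\in A$, $gB\subset B$ and $g^{-1}A\subset A$. So $\Sigma$ is a semigroup, and $\ell$ is additive on it by Theorem \ref{thm:orthogonal}. Every infinite product of elements of $\Sigma$ is therefore an infinite reduced word. The situation is symmetric under the exchange of $A$ with $B$ and of $g$ with $g^{-1}$.

\begin{lemma}\label{lem:neck}
Let $x^{-1}\in A$, $y\in xB$ and $\alpha\in\Phi_y\backslash\Phi_x$. Then $H_\alpha\subset xA^c$.
\end{lemma}

\begin{proof}
Write $y=xb$. Since $x^{-1}\perp b$, we have $\alpha=x\beta$ with $\beta\in\Phi_b$. All elements of $A$ are orthogonal to $b$, so $H_\beta\subset A^c$.
\end{proof}

\begin{lemma}\label{lem:pinning}
There are pairwise disjoint half-spaces $K_0,K_1,\dots,K_m$ with $m\geq3$, no two of which are cut by the same root, such that every $u\neq e$ satisfies $uK_i\cap K_i=\emptyset$ for some $i\geq1$.
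\end{lemma}

\begin{proof}
We first make three observations.

(1) Any finite family of half-spaces can be shrunk so that its members are pairwise disjoint and no root cuts two of them.

\emph{Proof of (1).} Given two members $K,K'$, use Lemma \ref{lem:halfspaces} (d) to shrink $K$ until it is disjoint from $K'$ or contained in $K'$. In the second case replace $K$ and $K'$ by two disjoint half-spaces in $K$. Do this for all pairs, and then apply Lemma \ref{lem:halfspaces} (e) to each member.

(2) If no root cuts two of the half-spaces $K_1,K_2,K_3$, then only finitely many $u$ satisfy $uK_i\cap K_i\neq\emptyset$ for $i=1,2,3$.

\emph{Proof of (2).} Let $\Xi$ be the set of $\alpha\in\Phi^+$ such that $H_\alpha$ meets at least two of the $K_i$. Such an $H_\alpha$ contains one of the $K_i$, so $\Xi$ is finite. For $y_i\in K_i$ and $x\in W$, formula \eqref{eq:distance} gives
$$\sum_i\ell(x^{-1}y_i)-\sum_i\ell(y_i)=3\ell(x)-2\sum_i|\Phi_x\cap\Phi_{y_i}|\geq\ell(x)-4|\Xi|.$$
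Suppose that $uy_i\in K_i$ as well. Apply this inequality to $u^{-1}$ and the $y_i$, and also to $u$ and the $uy_i$. Adding the results gives $\ell(u)\leq4|\Xi|$.

(3) For every $u\neq e$ there is a half-space $K$ with $uK\cap K=\emptyset$.

\emph{Proof of (3).} Assume the contrary. We claim that $K$ and $uK$ are nested for every half-space $K$. Otherwise take $x\in K\backslash uK$ and $x_0\in uK\backslash K$. The half-spaces $x_0^{-1}K$ and $x_0^{-1}uK^c$ do not contain $e$, so both contain $U_{x_0^{-1}x}$. By Proposition \ref{prop:cone} there is a half-space $K'\subset K\backslash uK$. Then $uK'\cap K'=\emptyset$, against the assumption.

Some half-space $K$ is not fixed by $u$. Passing to the complement if necessary, we get $uK\subsetneq K$ and hence $\bigcap_{n\geq0}u^nK=\emptyset$. For a half-space $K'\subset K$ this rules out $K'\subset uK'$. So $uK'\subsetneq K'$, and $e\in u^{-n}K'$ for all large $n$. This cannot hold for two disjoint half-spaces in $K$.

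Now choose $K_1,K_2,K_3$ as in (2). For each of the finitely many exceptional $u\neq e$, add a half-space given by (3). Add an arbitrary half-space $K_0$ and apply (1).
\end{proof}

By Lemma \ref{lem:halfspaces} (a) there are $x,y\in W$ with $xK_0^c\subset B$ and $yK_0^c\subset A$. For $1\leq i\leq m$ choose $g_i',g_i''\in W$ with $g_i'A^c\subset xK_i$ and $(g_i'')^{-1}B^c\subset yK_i$. These elements lie in $\Sigma$. The products $g_i=g_i'g_i''\in\Sigma^2$ satisfy
$$g_iB\subset xK_i,\qquad g_i^{-1}A\subset yK_i.$$
So each of the families $(g_iB)$ and $(g_i^{-1}A)$ inherits the properties of $K_1,\dots,K_m$.

\begin{definition}
Let $F_n$ be the set of products $g_{i_1}\cdots g_{i_n}$. Put $\theta=1-m^{-2}$.
\end{definition}

The elements of the $F_n$ are prefixes of the infinite reduced words $g_{i_1}g_{i_2}\cdots$. The half-spaces $g_{i_1}\cdots g_{i_n}B$ for different sequences of length $n$ are disjoint. In particular $|F_n|=m^n$.

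\begin{lemma}\label{lem:random}
Let $v,v'$ be independent and uniformly distributed in $F_n$, and let $u\in W$.

(a) If $u\neq e$, each of the events $uvB\cap vB\neq\emptyset$ and $uv^{-1}A\cap v^{-1}A\neq\emptyset$ has probability at most $\theta^n$.

(b) The event $uvB\cap v'B\neq\emptyset$ has probability at most $\theta^n$.
\end{lemma}

\begin{proof}
We use induction on $n$. Since $vg_iB\subset vB$, disjointness persists when further factors are appended.

(a) Given $v$, there is an $i$ such that $v^{-1}uvg_iB\cap g_iB=\emptyset$. So each new factor multiplies the probability of the first event by at most $1-m^{-1}\leq\theta$. The second event is symmetric.

(b) Given $v,v'$, put $z=(v')^{-1}uv$. It suffices to find $i,j$ with $zg_iB\cap g_jB=\emptyset$. Suppose that $zg_1B$ meets both $g_1B$ and $g_2B$. Its root does not cut both, so $zg_1B$ contains one of them. That one is disjoint from $zg_2B$.
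\end{proof}

We finish this section with the covering lemmas.

\begin{lemma}\label{lem:hat}
There are a constant $D$ and a map $x\mapsto\hat x$ from $W$ to $W$ such that, with $B_x=\hat xB$, the following hold.

(a) One has $\hat x^{-1}\in A$ and $d(x,\hat x)\leq D$.

(b) The half-space $B_x$ lies in $U_x\backslash\{e\}$ and contains an element at distance at most $D$ from $x$.

(c) If $\alpha\in\Phi^+$ and $H_\alpha$ meets $B_x$, then $\hat x\in H_\alpha$ or $H_\alpha\subset U_x$.
\end{lemma}

\begin{proof}
For $x\neq e$ choose $v$ with $vA^c\subset x^{-1}U_x$, using Proposition \ref{prop:cone} and Lemma \ref{lem:halfspaces} (a). By Theorem \ref{thm:known} (2), finitely many $v$ suffice for all $x$. Put $\hat x=xv$, and put $\hat e=g_1$. In all cases $\hat xA^c\subset U_x\backslash\{e\}$. This gives (a) and (b), and (c) follows from Lemma \ref{lem:neck}.
\end{proof}

\begin{lemma}\label{lem:overlap}
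There is a constant $N$ such that, for every upper set $U$, each element of $W$ lies in $B_x$ for at most $N$ elements $x\in\partial U$.
\end{lemma}

\begin{proof}
Fix $y$. Among the $x\in\partial U$ with $y\in B_x$, let $x_1$ have minimal length and let $x_2$ be arbitrary. Choose $s$ with $v=x_2s\notin U$. Then $v\leq x_2\leq y$ and $v\notin U_{x_1}$. For $\alpha\in\Phi_v$, the half-space $H_\alpha$ contains both $y$ and $v$. So $\alpha\in\Phi_{\hat x_1}$ by Lemma \ref{lem:hat} (c). Thus $v\leq\hat x_1$. Since $\ell(v)\geq\ell(x_1)-1\geq\ell(\hat x_1)-D-1$, we obtain $d(x_2,\hat x_1)\leq D+2$.
\end{proof}

\begin{lemma}\label{lem:tiling}
Let $U$ be an upper set, let $\Xi\subset\Phi^+$ be finite, and let $R=U\backslash\bigcup_{\alpha\in\Xi}H_\alpha$. There are an upper set $U'$ and a partition
$$R=Y\uplus\biguplus_{x\in M}B_x$$
such that all but finitely many elements of $Y$ are at distance at most $D$ from $\partial U'$. If $\Xi=\emptyset$, there are no exceptions.
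\end{lemma}

\begin{proof}
Run through $R$ in order of nondecreasing length. Put $x$ into $M$ if $B_x$ is disjoint from the $H_\alpha$, $\alpha\in\Xi$, and from the $B_{x_1}$ with $x_1$ already in $M$. Then $B_x\subset R$ for $x\in M$. Let $U'$ be the union of the $H_\alpha$, $\alpha\in\Xi$, and the $B_x$, $x\in M$. It is an upper set. Let $Y=R\backslash U'$.

Let $x\in Y$. Since $x\notin U'$, it suffices to bound its distance from $U'$. If $x\in M$, use Lemma \ref{lem:hat} (b). Otherwise $B_x$ meets a half-space $K\subset U'$ which is either some $H_\alpha$ with $\alpha\in\Xi$ or some $B_{x_1}$ with $\ell(x_1)\leq\ell(x)$. If $\hat x\in K$, we are done. If not, then $K\subset U_x$ by Lemma \ref{lem:hat} (c).

For each $\alpha\in\Xi$, only finitely many $x$ satisfy $H_\alpha\subset U_x$. These are the exceptions. If $K=B_{x_1}$, then $K$ contains an element $y$ with $\ell(y)\leq\ell(x_1)+D\leq\ell(x)+D$. As $y\geq x$, we get $d(x,y)\leq D$.
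\end{proof}

\section{Averaging Over Infinite Reduced Words}\label{sec:average}

The next lemma contains the ping-pong identities for the Hecke operators.

\begin{lemma}\label{lem:pingpong}
(a) If $g\in\Sigma$, then $T_gP_B=\lambda_gP_B$ and $P_AT_g=P_A\lambda_g$.

(b) If $g\in\Sigma^2$, then $P_{B^c}T_gP_{A^c}=0$.
\end{lemma}

\begin{proof}
(a) Apply Lemma \ref{lem:hecke} (a) to $g$ and $B$, and to $g^{-1}$ and $A$.

(b) Write $g=g'g''$ with $g',g''\in\Sigma$, and let $y\in A^c$, $z\in B^c$. By Lemma \ref{lem:neck}, every $\alpha\in\Phi_g\backslash\Phi_{g'}$ satisfies $H_\alpha\subset g'A^c\subset B$. Hence $|\Phi_g\cap\Phi_z|\leq\ell(g')$. By symmetry $|\Phi_{g^{-1}}\cap\Phi_y|\leq\ell(g'')$. Also $z\neq gy$, because $gy\in B$. So $\langle T_g\delta_y,\delta_z\rangle=0$ by Lemma \ref{lem:hecke} (b).
\end{proof}

Define a completely positive map $\Theta$ on $\BB(\ell^2(W))$ by $\Theta(b)=m^{-1}\sum_iT_{g_i}bT_{g_i}^*$. Since $\ell$ is additive on $\Sigma$, we have $\Theta^n(b)=m^{-n}\sum_{w\in F_n}T_wbT_w^*$. Put
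$$h_n=m^{-n}\sum_{w\in F_n}T_wT_w^*,\qquad h_n'=m^{-n}\sum_{w\in F_n}T_w^*T_w.$$
These are positive elements of $\cH$ of trace $1$.

\begin{lemma}\label{lem:estimate}
There is a constant $C$ such that the following hold for all $n\geq1$.

(a) If $w\in F_n$, then $\|T_w\|\leq Cn$.

(b) If $(b_w)_{w\in F_n}$ are bounded operators with $P_Ab_wP_A=0$, then
$$\Big\|m^{-n}\sum_{w\in F_n}T_wb_wT_w^*\Big\|\leq Cm^{-n/2}\max_w\|b_w\|.$$
Moreover, the sequences $h_n$ and $h_n'$ converge in norm.
\end{lemma}

\begin{proof}
Let $c=\max_i\|T_{g_i}\|$. For $w=w'g_i\in F_n$, Lemma \ref{lem:pingpong} gives
$$T_wP_{A^c}=\lambda_{w'}P_BT_{g_i}P_{A^c}.$$
This operator has norm at most $c$ and range in $\ell^2(w'B)$. From $T_wT_{g_j}=T_wP_{A^c}T_{g_j}+T_wP_A\lambda_{g_j}$ we get $\|T_{wg_j}\|\leq c^2+\|T_w\|$. This proves (a).

The sets $w'B$ with $w'\in F_{n-1}$ are disjoint, so $\sum_{w\in F_n}T_wP_{A^c}T_w^*\leq mc^2$. In (b) write $b_w=P_{A^c}b_w+P_Ab_wP_{A^c}$. To both terms apply the inequality
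$$\Big\|\sum X_wZ_wY_w^*\Big\|\leq\Big\|\sum X_wX_w^*\Big\|^{1/2}\Big\|\sum Y_wY_w^*\Big\|^{1/2}\max\|Z_w\|.$$
This bounds the left side of (b) by
\begin{equation}\label{eq:rough}
2cm^{(1-n)/2}\|h_n\|^{1/2}\max_w\|b_w\|.
\end{equation}
By Lemma \ref{lem:pingpong} (a) we may take $b_w=h_1-1$ for all $w$. As $\|h_n\|\geq1$, this gives $\|h_{n+1}-h_n\|\leq c'm^{-n/2}\|h_n\|$ for a constant $c'$. The product $\prod_n(1+c'm^{-n/2})$ converges, so the $h_n$ are bounded and form a Cauchy sequence. Now (b) follows from \eqref{eq:rough}. The $h_n'$ converge by symmetry.
\end{proof}

\begin{definition}
Let $h=\lim h_n$ and $h'=\lim h_n'$. Let $\cJ$ be the closed ideal of $\cA$ generated by $h$.
\end{definition}

The elements $h,h'$ are positive, and $\tau(h)=\tau(h')=1$.

\begin{theorem}\label{thm:average}
For every $a\in\cA$, the sequence $\Theta^n(a)$ converges in norm to $\tau(ah')h$.
\end{theorem}

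\begin{proof}
The norms $\|\Theta^n\|=\|h_n\|$ are bounded, so we may assume that $a\in\cH$. By Lemma \ref{lem:pingpong} (a),
$$P_A\Theta^n(a)P_A=m^{-n}\sum_{v\in F_n}\lambda_vP_{v^{-1}A}\,a\,P_{v^{-1}A}\lambda_v^{-1}.$$
By Lemmas \ref{lem:hecke} (d) and \ref{lem:random} (a), the proportion of summands which are not multiples of $P_A$ is at most $|E(a)|\theta^n$. Hence $\Theta^n(a)=c_n+b+b'$, where $c_n$ is a scalar, $P_AbP_A=0$ and $\|b'\|\leq|E(a)|\theta^n\|a\|$. Apply further powers of $\Theta$ and use Lemma \ref{lem:estimate} (b). This gives
$$\limsup_{j\to\infty}\|\Theta^j(a)-c_nh\|\leq|E(a)|\theta^n\|a\|\,\|h\|.$$
Since $n$ is arbitrary, $\Theta^j(a)$ converges to a multiple of $h$. The coefficient is $\lim_j\tau(\Theta^j(a))=\lim_j\tau(ah_j')=\tau(ah')$.
\end{proof}

\begin{corollary}\label{cor:ideal}
(a) A closed ideal $\mathcal I$ of $\cA$ satisfies $\cJ\subset\mathcal I$ or $\mathcal I\cJ=0$. In particular $\cJ$ is simple.

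(b) Every tracial state $\varphi$ of $\cA$ agrees with $\varphi(h)\tau$ on $\cJ$.
\end{corollary}

\begin{proof}
Since $\Theta^n(h')\to\tau(h'^2)h$ and $\tau(h'^2)>0$, the closed ideal generated by $h'$ contains $\cJ$.

(a) If $\tau(ah')\neq0$ for some $a\in\mathcal I$, then $h\in\mathcal I$ by Theorem \ref{thm:average}. Otherwise $\tau(a^*ah')=0$ for all $a\in\mathcal I$. Since $\tau$ is a faithful trace, this gives $\mathcal Ih'=0$ and hence $\mathcal I\cJ=0$. Closed ideals of $\cJ$ are ideals of $\cA$, so $\cJ$ is simple.

(b) For $a\in\cA$ we have $\varphi(ah')=\lim\varphi(\Theta^n(a))=\varphi(h)\tau(ah')$. As $\varphi$ and $\tau$ are traces, $\varphi=\varphi(h)\tau$ on the closed ideal generated by $h'$.
\end{proof}

\section{Growth of Representations And Simplicity}\label{sec:simple}

Let $\pi$ be a representation of $\cA$ on $\cE$ which vanishes on $\cJ$. We write $t_x=\pi(T_x)$, and for $Y\subset W$ we put
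$$\Lambda(Y)=\sum_{x\in Y}t_xt_x^*.$$
An inequality $\Lambda(Y)\leq C$ means that all finite partial sums are at most $C$. The series then converges strongly.

As in the boundary approach to $C^*$-simplicity \cite{KK}, we use Arveson's theorem to extend $\pi$ to a unital completely positive map $\rho:\BB(\ell^2(W))\to\BB(\cE)$. It satisfies $\rho(aba')=\pi(a)\rho(b)\pi(a')$ for $a,a'\in\cA$. See \cite{BO} Sections 1.5 and 1.6.

\begin{lemma}\label{lem:observe}
There are $b_0=b_0^*\in\cH$, $a_0\in\cC$ and $c_0>0$, independent of $\pi$ and $\rho$, such that
$$b_0=P_Ba_0+a_0^*P_B,\qquad\pi(b_0)\geq1,\qquad\rho(P_B)\geq c_0.$$
\end{lemma}

\begin{proof}
Choose $n$ with $\|h_n-h\|\leq\frac12$. Then $\pi(1-h_n)\geq\frac12$, while $P_A(1-h_n)P_A=0$ by Lemma \ref{lem:pingpong} (a). Put
$$b_0=2q_{g_1}^{-1}\,T_{g_1}(1-h_n)T_{g_1}^*,\qquad a_0=b_0(1-\tfrac12P_B).$$
Then $\pi(b_0)\geq1$ by \eqref{eq:compare}. Lemma \ref{lem:pingpong} (b) gives $P_{B^c}T_{g_1}=P_{B^c}T_{g_1}P_A$, so $P_{B^c}b_0P_{B^c}=0$. This is equivalent to $b_0=P_Ba_0+a_0^*P_B$.

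For $\epsilon>0$ put $a_\epsilon=\epsilon^{-1}P_B-\epsilon a_0$. Then
\begin{equation}\label{eq:square}
\epsilon^{-2}P_B=a_\epsilon^*a_\epsilon+b_0-\epsilon^2a_0^*a_0.
\end{equation}
Choose $\epsilon$ with $\epsilon^2\|a_0\|^2\leq\frac12$ and apply $\rho$. We get $\rho(P_B)\geq\epsilon^2/2$.
\end{proof}

Since $P_{B_x}=T_{\hat x}P_BT_{\hat x}^*$ by Lemma \ref{lem:hecke} (a), it follows that
\begin{equation}\label{eq:observe}
\rho(P_{B_x})\geq c_0\,t_{\hat x}t_{\hat x}^*\qquad(x\in W).
\end{equation}

\begin{proposition}\label{prop:growth}
For every $r\geq0$ there is a constant $C_r$, independent of $\pi$, with the following property. If $U$ is an upper set and all elements of $Y$ are at distance at most $r$ from $\partial U$, then $\Lambda(Y)\leq C_r$.
\end{proposition}

\begin{proof}
By \eqref{eq:observe} and Lemma \ref{lem:overlap} we have $\sum_{x\in\partial U}t_{\hat x}t_{\hat x}^*\leq N/c_0$. The set $Y$ is covered by the balls of radius $r+D$ around the $\hat x$ with $x\in\partial U$. These balls have the same finite cardinality, so the assertion follows from \eqref{eq:compare}.
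\end{proof}

Put
$$Q_n=\sum_{\ell(x)=n}T_xT_x^*=\sum_{\ell(x)=n}T_x^*T_x.$$
The elements of length $n\geq1$ form the boundary of the upper set $\{x\mid\ell(x)\geq n\}$. Therefore
\begin{equation}\label{eq:sphere}
\pi(Q_n)\leq C_0\qquad(n\geq1).
\end{equation}

The next lemma goes in the opposite direction. It is a standard approximation argument; compare the non-simplicity results of \cite{CKL}.

\begin{lemma}\label{lem:tempered}
Let $(W,S)$ be any Coxeter system of finite rank. Let $\sigma$ be an irreducible representation of $\cH$ on a finite dimensional space $\cE$. Suppose that $\sum_xr^{\ell(x)}\|\sigma(T_x)\|^2<\infty$ for all $0<r<1$. Then $\sigma$ extends to $\cA$.
\end{lemma}

\begin{proof}
Define $\iota_r:\cE\to\ell^2(W)\otimes\cE$ by $\iota_r\zeta=\sum_xr^{\ell(x)}\delta_x\otimes\sigma(T_x)^*\zeta$. Grouping $x$ with $sx$ shows that $(T_s\otimes1)\iota_r\zeta-\iota_r\sigma(T_s)\zeta$ equals
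$$(1-r)\sum_{\ell(sx)>\ell(x)}r^{\ell(x)}\big(\delta_{sx}\otimes\sigma(T_x)^*\zeta-\delta_x\otimes\sigma(T_{sx})^*\zeta\big).$$
This vector has norm at most $(r^{-1}-1)\|\iota_r\zeta\|$. Rescale $\iota_r$ to have norm $1$. Then $(a\otimes1)\iota_r-\iota_r\sigma(a)\to0$ as $r\to1$, for every $a\in\cH$. Every cluster point of $\iota_r^*\iota_r$ is positive, has norm $1$ and commutes with $\sigma(\cH)$. So it equals $1$. Hence $\iota_r^*(a\otimes1)\iota_r\to\sigma(a)$, and $\|\sigma(a)\|\leq\|a\|$.
\end{proof}

\begin{theorem}\label{thm:simple}
Let $W$ be indefinite and let $0<q_s\leq1$ for all $s$. The following are equivalent.

(1) The algebra $C^*_{r,q}(W)$ is simple.

(2) The algebra $C^*_{r,q}(W)$ has a unique tracial state.

(3) One has $\omega(q)>1$.
\end{theorem}

\begin{proof}
Suppose that $\omega(q)\leq1$. By Lemma \ref{lem:tempered} the character $T_w\mapsto q_w^{1/2}$ extends to $\cA$. Its kernel is a proper non-zero ideal, and it is a tracial state different from $\tau$. So (1) and (2) fail.

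Suppose that $\omega(q)>1$. If $\cJ\neq\cA$, there is a non-zero representation vanishing on $\cJ$. Then \eqref{eq:compare} and \eqref{eq:sphere} give $\sum_{\ell(x)=n}q_x\leq C_0$ for all $n\geq1$, which is impossible. So $\cJ=\cA$, and (1) and (2) follow from Corollary \ref{cor:ideal}.
\end{proof}

\begin{corollary}\label{cor:reducible}
Let $(W,S)$ be any Coxeter system of finite rank and let $0<q_s\leq1$ for all $s$. Then $C^*_{r,q}(W)$ is simple if and only if it has a unique tracial state, if and only if $\omega>1$ for every irreducible component with its parameters.
\end{corollary}

\begin{proof}
The algebra is the minimal tensor product of the algebras of the components. If one component has $\omega\leq1$, its algebra has a character by Lemma \ref{lem:tempered}. This yields a proper non-zero ideal and a second tracial state of the tensor product. Suppose that all components have $\omega>1$. They then have exponential growth, so they are indefinite and Theorem \ref{thm:simple} applies. Simplicity passes to minimal tensor products by Takesaki's theorem. So does uniqueness of the tracial state, because $\varphi(\,\cdot\otimes b)$ is a positive trace for every tracial state $\varphi$ and $b\geq0$.
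\end{proof}

\begin{example*}
Let $W$ be the $(2,3,7)$ triangle reflection group. All of its proper parabolic subgroups are finite. Its generators are conjugate, so there is one parameter $q$, which we now allow to be any positive number. The growth rate of $W$ is Lehmer's number $\mu=1.17628\ldots$. Hence $C^*_{r,q}(W)$ is simple exactly when $\mu^{-1}<q<\mu$.
\end{example*}

\section{Ideals And Traces for Arbitrary Parameters}\label{sec:quotient}

The aim of this section is to show that $\cA/\cJ$ is finite dimensional. The bound \eqref{eq:sphere} allows $\sum_{\ell(x)\leq n}t_xXt_x^*$ to grow linearly in $n$. We first show that this sum is bounded in terms of $\|X\|$ alone when $X$ is a sum of commutators with the $t_s$.

\begin{proposition}\label{prop:harnack}
There is a constant $C$ with the following property. Let $\pi$ be a representation of $\cA$ on $\cE$ which vanishes on $\cJ$. Let $X$ lie in the norm closure of $\sum_{s\in S}[t_s,\BB(\cE)]$. Then for all $n\geq0$,
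$$\Big\|\sum_{\ell(x)\leq n}t_xXt_x^*\Big\|\leq C\|X\|.$$
\end{proposition}

\begin{proof}
The relation $t_s^2=1+p_st_s$ gives $t_s[t_s,Z]t_s=-[t_s,Z]$. By continuity, and by taking real and imaginary parts, we may therefore assume that
$$X=\sum_{s\in S}X_s,\qquad X_s=X_s^*,\qquad t_sX_st_s=-X_s,\qquad\|X\|\leq1.$$
We have no bound on the $\|X_s\|$. The constants below do not depend on the $X_s$ or on $\pi$.

\emph{Step 1. A bimodule map attached to $X$.} Call $Y\subset W$ \emph{small} if $\Lambda(Y)$ is bounded. The series $\sum_{x\in Y}t_xX_st_x^*$ then converges absolutely in the weak operator topology. For a set $R$ with small boundary define the self-adjoint operator
$$\Gamma(R)=\sum_{s\in S}\ \sum_{x\in R,\ xs\notin R}t_xX_st_x^*.$$
The boundary of any $R\in\mathscr U$ lies within distance $1$ of a finite union of sets $\partial H_\alpha$ with $\alpha\in\Phi^+$. So it is small by Proposition \ref{prop:growth}. We have $\Gamma(W)=0$ and $\Gamma(\{x\})=t_xXt_x^*$. Moreover $t_{xs}X_st_{xs}^*=-t_xX_st_x^*$, so the two terms belonging to an edge between different parts of a partition cancel. Thus
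\begin{equation}\label{eq:additive}
\Gamma\Big(\biguplus_jR_j\Big)=\sum_j\Gamma(R_j)\quad\text{whenever }\bigcup_j\partial R_j\text{ is small}.
\end{equation}

In particular $\Gamma$ is finitely additive on $\mathscr U$. By Lemma \ref{lem:hecke} (c), the formula $\Gamma(P_Ra)=\Gamma(R)\pi(a)$, for $R\in\mathscr U$ and $a\in\cH$, defines a map $\Gamma:\cC\to\BB(\cE)$ of right $\cH$-modules. We claim that it is also a map of left modules. Let $s\in S$, and let $R\in\mathscr U$ be contained in $H_{-\alpha_s}$. Then $P_{sR}=T_sP_RT_s$. Also $\Gamma(sR)=t_s\Gamma(R)t_s$, since $t_{sx}=t_st_x$ for $x\in R$. Therefore
$$\Gamma(T_sP_R)=\Gamma(P_{sR}T_s^{-1})=t_s\Gamma(R),\qquad\Gamma(T_s^{-1}P_{sR})=\Gamma(P_RT_s)=t_s^{-1}\Gamma(sR).$$
The projections $P_R$ and $P_{sR}$ of this kind span $\cD$, and $T_s=T_s^{-1}+p_s$. The claim follows.

\emph{Step 2. Approximate positivity.} Since $\rho(P_B)\geq c_0$, there is a least $\kappa\geq0$ such that the bimodule map $\Psi=\kappa\rho+\Gamma$ satisfies $\Psi(P_B)\geq0$. We have $\Psi(1)=\kappa$, and $\Psi(P_{B_x})=t_{\hat x}\Psi(P_B)t_{\hat x}^*\geq0$ for all $x$.

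Let $R\in\mathscr U$ be as in Lemma \ref{lem:tiling}, with its partition $R=Y\uplus\biguplus_{x\in M}B_x$. By Proposition \ref{prop:growth}, $\Lambda(Y)$ is at most a constant $C(R)$. When $R$ is an upper set we can take $C(R)=C_D$. Positivity of $\rho$ gives $\sum_{x\in M}\rho(P_{B_x})\leq\rho(P_R)$. By \eqref{eq:observe},
$$\Lambda(\partial B_x)=t_{\hat x}\Lambda(\partial B)t_{\hat x}^*\leq C_0c_0^{-1}\rho(P_{B_x}).$$
So $Y\cup\bigcup_{x\in M}\partial B_x$ is small, and \eqref{eq:additive} applies to the partition of $R$ into the $B_x$ and the points of $Y$. We obtain
\begin{equation}\label{eq:lower}
\Psi(P_R)\geq\sum_{x\in M}\Psi(P_{B_x})+\sum_{y\in Y}t_yXt_y^*\geq-C(R).
\end{equation}

Now let $a\in\cC$. By Lemma \ref{lem:hecke} (c) we can write $a=\sum_RP_Ra_R$ with $a_R\in\cH$, where $R$ runs over the atoms of the Boolean algebra generated by finitely many half-spaces. Each atom has the form required in Lemma \ref{lem:tiling}, so it satisfies \eqref{eq:lower}. As $\sum_R\Psi(P_R)=\kappa$, we also get $\Psi(P_R)\leq\kappa+\sum_{R'\neq R}C(R')$. Finally $\Psi(a^*a)=\sum_R\pi(a_R)^*\Psi(P_R)\pi(a_R)$. So there is a constant $C(a)>0$, depending only on $a$, such that
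\begin{equation}\label{eq:twosided}
-C(a)\leq\Psi(a^*a)\leq C(a)(\kappa+1).
\end{equation}

\emph{Step 3. The bound on $\kappa$.} Choose $\epsilon$ with $\epsilon^2C(a_0)=\frac12$ and apply $\Psi$ to \eqref{eq:square}. We have $\Psi(b_0)=\kappa\pi(b_0)\geq\kappa$, so \eqref{eq:twosided} gives
$$\epsilon^{-2}\Psi(P_B)\geq-C(a_\epsilon)+\kappa-\tfrac12(\kappa+1).$$
If the right side were positive, then $\kappa$ could be decreased, because $\rho(P_B)\leq1$. Hence $\kappa\leq1+2C(a_\epsilon)$.

Apply \eqref{eq:lower} to the upper set $R=\{x\mid\ell(x)>n\}$. Since $\Gamma(W)=0$, we find
$$\sum_{\ell(x)\leq n}t_xXt_x^*=-\Gamma(R)\leq\kappa+C_D\leq1+2C(a_\epsilon)+C_D.$$
The same bound holds for $-X$.
\end{proof}

For any $Z$, the quadratic relation shows that $Z+t_sZt_s$ commutes with $t_s$. Grouping $x$ with $sx$, we see that the sum of an absolutely convergent series $\sum_{x\in W}t_xXt_x^*$ commutes with $\pi(\cA)$.

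\begin{proposition}\label{prop:finite}
The algebra $\cA/\cJ$ is finite dimensional.
\end{proposition}

\begin{proof}
We first show that every irreducible representation $\pi$ of $\cA/\cJ$ is finite dimensional. Suppose that $\pi$ is not. Then no non-zero trace class operator commutes with all $t_s$. By the Hahn-Banach theorem, the commutators $[t_s,Z]$ with $Z$ compact span a dense subspace of the compact operators. So Proposition \ref{prop:harnack} applies to every projection $X$ of finite rank. Letting $X$ increase to $1$ gives $\Lambda(W)\leq C$.

Now let $X$ be the projection onto a unit vector $\eta$. We have $\sum_x\|t_x\eta\|^2=\langle\Lambda(W)\eta,\eta\rangle\leq C$. So $\sum_xt_xXt_x^*$ converges absolutely in trace norm. Its sum is a non-zero trace class operator which commutes with all $t_s$. This is a contradiction.

It remains to show that the spectrum of $\cA/\cJ$ is finite. It is compact, so otherwise it has a non-isolated point $\sigma$. Fix a unit vector $\eta$ for $\sigma$, with vector state $\varphi$. There are irreducible representations $\pi_k$ of $\cA/\cJ$, inequivalent to $\sigma$, and unit vectors $\eta_k$ whose vector states $\varphi_k$ converge pointwise to $\varphi$. See \cite{Dixmier} 3.1.8 and 3.4.10.

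On the finite dimensional space of $\pi_k\oplus\sigma$ consider $X_k=\langle\,\cdot\,,\eta\rangle\eta_k$. For the trace form, this operator is perpendicular to the commutant $\mathbb C\oplus\mathbb C$. So it is a sum of commutators with the $t_s$. We have
$$\langle t_xX_kt_x^*\eta,\eta_k\rangle=\varphi_k(T_x)\overline{\varphi(T_x)}.$$
Thus Proposition \ref{prop:harnack} gives $|\sum_{\ell(x)\leq n}\varphi_k(T_x)\overline{\varphi(T_x)}|\leq C$. Let $k\to\infty$ and then $n\to\infty$. We obtain $\sum_x|\varphi(T_x)|^2\leq C$.

Consider the linear functionals $\psi$ on the matrix algebra $\sigma(\cH)$ for which $x\mapsto\psi(\sigma(T_x))$ is square summable. By the multiplication rule of $\cH$ they form a sub-bimodule of the dual space. It is non-zero, so it is the whole dual space. Therefore $\|\sigma(Q_n)\|\to0$. This sequence is submultiplicative, because $Q_{n+n'}\leq\sum_{\ell(x)=n}T_xQ_{n'}T_x^*$. Hence it decays exponentially. By \eqref{eq:sphere} and the Cauchy-Schwarz inequality,
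$$\sum_{\ell(x)=n}\|t_xX_kt_x^*\|=\sum_{\ell(x)=n}\|\pi_k(T_x)\eta_k\|\,\|\sigma(T_x)\eta\|\leq\big(C_0\|\sigma(Q_n)\|\big)^{1/2}$$
for $n\geq1$. So $\sum_xt_xX_kt_x^*$ converges absolutely, uniformly in $k$. Its sum intertwines $\sigma$ with $\pi_k$, and is therefore zero. Thus $\sum_x\varphi_k(T_x)\overline{\varphi(T_x)}=0$ for all $k$. In the limit we get $\sum_x|\varphi(T_x)|^2=0$, which contradicts $\varphi(1)=1$.
\end{proof}

\begin{theorem}\label{thm:structure}
Let $W$ be indefinite and let $q$ be arbitrary. Up to equivalence, $\cH$ has only finitely many irreducible finite dimensional representations $\sigma$ with $\sup_n\|\sigma(Q_n)\|<\infty$. Call them $\sigma_1,\dots,\sigma_k$, where $k\geq0$.

(1) The ideal $\cJ$ is simple and has a unique tracial state. The $\sigma_i$ extend to $\cA=C^*_{r,q}(W)$ and give an exact sequence
$$0\longrightarrow\cJ\longrightarrow\cA\longrightarrow\bigoplus_{i=1}^kM_{\dim\sigma_i}(\mathbb C)\longrightarrow0.$$

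(2) Every closed ideal of $\cA$ either contains $\cJ$ or is finite dimensional. There are only finitely many closed ideals.

(3) The tracial states of $\cA$ form a simplex with $k+1$ vertices. These are the canonical extension of the tracial state of $\cJ$ and the normalized characters of the $\sigma_i$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:finite} and \eqref{eq:sphere}, the irreducible representations of $\cA/\cJ$ are finite in number, finite dimensional, and satisfy $\sup_n\|\sigma(Q_n)\|<\infty$. Conversely, an irreducible finite dimensional $\sigma$ with this bound extends to $\cA$ by Lemma \ref{lem:tempered}, since $\sum_{\ell(x)=n}\|\sigma(T_x)\|^2\leq\operatorname{Tr}\sigma(Q_n)$. It vanishes on $\cJ$, because $\cJ$ is simple and infinite dimensional. This gives the exact sequence.

Let $(e_j)$ be an approximate unit of $\cJ$. A bounded positive trace $\psi$ on $\cJ$ has the canonical extension $\tilde\psi(a)=\lim_j\psi(ae_j)$, which is a positive trace on $\cA$. So Corollary \ref{cor:ideal} (b) shows that the normalization of $\tau|_{\cJ}$ is the only tracial state of $\cJ$. This proves (1). If $\varphi$ is a tracial state of $\cA$ and $\psi=\varphi|_{\cJ}$, then $\varphi-\tilde\psi$ is a positive trace vanishing on $\cJ$. This proves (3).

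The annihilator of $\cJ$ embeds in $\cA/\cJ$, so it is finite dimensional. By Corollary \ref{cor:ideal} (a), every closed ideal contains $\cJ$ or lies in this annihilator. This proves (2).
\end{proof}

\begin{remark*}
The ideal $\cJ$ need not be a direct summand. Suppose that $\omega(q)=1$. The character $T_w\mapsto q_w^{1/2}$ is then one of the $\sigma_i$. The sequence $\sum_{\ell(w)=n}q_w$ is submultiplicative, so all its terms are at least $1$. An eigenvector for this character would be a multiple of $\sum_wq_w^{1/2}\delta_w$, which is not in $\ell^2(W)$. So $\cA/\cJ$ can have representations which do not occur in $\ell^2(W)$.
\end{remark*}

\section{Selflessness And Strict Comparison}\label{sec:selfless}

Let $\cA^{\mathcal U}$ be the norm ultrapower of $\cA$ for a free ultrafilter $\mathcal U$, with the limit trace. By \cite{Robert} Theorem 2.6, the pair $(\cA,\tau)$ is \emph{selfless} if the diagonal embedding $\cA\to\cA^{\mathcal U}$ extends to a trace preserving embedding of a reduced free product $(\cA,\tau)*(\mathcal B,\tau')$, where $\mathcal B\neq\mathbb C$ and $\tau'$ is a faithful tracial state. By \cite{Robert} Theorem 3.1, a selfless tracial $C^*$-algebra is simple, has stable rank one, and has strict comparison of positive elements with respect to its trace.

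The following criterion is due to Ozawa \cite{Ozawa}. We recall the argument for the form used here.

\begin{lemma}\label{lem:ozawa}
Suppose that there are $L_n\in\BB(\ell^2(W))$ with $L_n+L_n^*\in\cA$ and $\|L_n^*aL_n-\tau(a)\|\to0$ for all $a\in\cA$. Then $(\cA,\tau)$ is selfless.
\end{lemma}

\begin{proof}
The sequence defines an isometry $L$ in $\BB(\ell^2(W))^{\mathcal U}$ with $L^*aL=\tau(a)$ for $a\in\cA$ and with $L+L^*\in\cA^{\mathcal U}$. The universal $C^*$-algebra generated by a unital copy of $\cA$ and an isometry $L$ satisfying $L^*aL=\tau(a)$ is the Toeplitz-Pimsner algebra of the correspondence $L^2(\cA,\tau)\otimes\cA$. Inside it, $\cA$ and $L+L^*$ generate the reduced free product of $(\cA,\tau)$ and $C[-2,2]$ with the semicircle law. See \cite{Pimsner} and \cite{BO} Sections 4.6--4.8. So the diagonal embedding extends to a $*$-homomorphism from this free product to $\cA^{\mathcal U}$. A reduced free product of a tracial algebra different from $\mathbb C$ with a diffuse abelian algebra is simple and has a unique tracial state \cite{Dykema}. Hence the homomorphism is injective and preserves the trace.
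\end{proof}

\begin{lemma}\label{lem:middle}
There is an operator $Z=P_BZ$ with $Z+Z^*\in\cH$ such that $P_AT_vZ^*ZT_v^*P_A=P_A$ for all $v\in\Sigma$.
\end{lemma}

\begin{proof}
Let $B=H_\beta$ and $u=s_\beta$. Then $u^{-1}=u\in B$ and $uA\subset uB^c=B$. So $T_uP_A=\lambda_uP_A$ and $P_AT_uP_A=0$. Put $b=T_{g_1}T_uT_{g_1}^*$, a self-adjoint element of $\cH$. Lemma \ref{lem:pingpong} gives
$$P_{B^c}bP_{B^c}=0,\qquad bP_A=\lambda_{g_1ug_1^{-1}}P_A.$$
Let $Z=P_Bb(1-\frac12P_B)$. Then $Z+Z^*=b$ and $ZP_A=bP_A$, so $Z$ is isometric on $\ell^2(A)$. For $v\in\Sigma$ the operator $T_v^*$ maps $\ell^2(A)$ isometrically into itself.
\end{proof}

\begin{proposition}\label{prop:creation}
Let $a_1,\dots,a_r\in\cH$, put $f=\sum_ia_iha_i^*$, and let $\mathcal F\subset\cH$ be finite. There are operators $L_k$ with $L_k+L_k^*\in\cH$ such that $L_k^*aL_k\to\tau(af)f$ in norm for all $a\in\mathcal F$.
\end{proposition}

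\begin{proof}
Let $E$ be the union of $\{e\}$ and the sets $E(a_i^*aa_j)$ of Lemma \ref{lem:hecke} (d), for $a\in\mathcal F$ and $1\leq i,j\leq r$. Fix $k\geq1$ and let $I=\{1,\dots,r\}\times F_k$. For $\mu=(i,w)\in I$ write $a_\mu=a_i$ and $w_\mu=w$.

Let $n$ be the least positive integer with $|E|\,|I|^4\theta^n<1$. Then $n=O(k)$. For $(\mu,\nu)\in I^2$ choose $v_{\mu\nu}\in F_n$ independently and uniformly, and put $x_{\mu\nu}=w_\mu v_{\mu\nu}\in\Sigma$. Consider the conditions
\begin{equation}\label{eq:position}
ux_{\mu\nu}B\cap x_{\mu'\nu'}B=\emptyset,
\end{equation}
where $u\in E$, and where $u\neq e$ if $(\mu,\nu)=(\mu',\nu')$. By Lemma \ref{lem:random}, applied to $w_{\mu'}^{-1}uw_\mu$, each of them fails with probability at most $\theta^n$. So we can fix a choice for which they all hold. With $Z$ as in Lemma \ref{lem:middle}, define
$$L_k=m^{-k}\sum_{\mu,\nu\in I}a_\mu T_{x_{\mu\nu}}\,Z\,T_{x_{\nu\mu}}^*a_\nu^*.$$
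Exchanging $\mu$ and $\nu$ shows that $L_k^*$ is the same sum with $Z^*$ in place of $Z$. Hence $L_k+L_k^*\in\cH$.

Let $a\in\mathcal F$. For $x\in\Sigma$ we have $T_xZ=\lambda_xZ=P_{xB}\lambda_xZ$. By \eqref{eq:position} and Lemma \ref{lem:hecke} (d), the mixed terms of $L_k^*aL_k$ vanish, and the compression of $a_\mu^*aa_\mu$ to $\ell^2(x_{\mu\nu}B)$ is a scalar $\xi_{\mu\nu}$. Therefore
$$L_k^*aL_k=m^{-2k}\sum_{\mu,\nu}\xi_{\mu\nu}Y_{\mu\nu},\qquad Y_{\mu\nu}=a_\nu T_{x_{\nu\mu}}Z^*ZT_{x_{\nu\mu}}^*a_\nu^*\geq0.$$

We first sum over $\nu$. The operators $b_{\nu\mu}=T_{v_{\nu\mu}}Z^*ZT_{v_{\nu\mu}}^*-1$ satisfy $P_Ab_{\nu\mu}P_A=0$ by Lemma \ref{lem:middle}. They have norm $O(k^2)$ by Lemma \ref{lem:estimate} (a). Since $Y_{\mu\nu}=a_\nu T_{w_\nu}(1+b_{\nu\mu})T_{w_\nu}^*a_\nu^*$, Lemma \ref{lem:estimate} (b) gives
\begin{equation}\label{eq:rows}
\Big\|m^{-k}\sum_\nu Y_{\mu\nu}-\sum_ia_ih_ka_i^*\Big\|=O(k^2m^{-k/2})
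\end{equation}
uniformly in $\mu$. So $m^{-k}\sum_\nu Y_{\mu\nu}\to f$ uniformly in $\mu$.

Next put $\xi_\mu=m^{-1}\sum_j\langle a_\mu^*aa_\mu\delta_{w_\mu g_j},\delta_{w_\mu g_j}\rangle$. Since $\langle b\delta_y,\delta_y\rangle=\tau(bT_yT_y^*)$ for $b\in\cA$, we have
\begin{equation}\label{eq:scalars}
m^{-k}\sum_\mu\xi_\mu=\sum_i\tau(a_i^*aa_ih_{k+1})\longrightarrow\tau(af).
\end{equation}
By Lemmas \ref{lem:hecke} (d) and \ref{lem:random} (a), the compression of $a_\mu^*aa_\mu$ to $\ell^2(w_\mu B)$ is a scalar for all $\mu$ outside a subset of $I$ of proportion at most $|E|\theta^k$. When it is a scalar, $\xi_{\mu\nu}=\xi_\mu$ for all $\nu$.

All $\xi_{\mu\nu}$ and $\xi_\mu$ have modulus at most $\max_i\|a_i^*aa_i\|$, and the $Y_{\mu\nu}$ are positive. So by \eqref{eq:rows}, replacing each $\xi_{\mu\nu}$ by $\xi_\mu$ changes $L_k^*aL_k$ by $O(\theta^k)$ in norm. The assertion now follows from \eqref{eq:rows} and \eqref{eq:scalars}.
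\end{proof}

\begin{theorem}\label{thm:selfless}
Let $W$ be indefinite and let $0<q_s\leq1$ for all $s$. Then $(C^*_{r,q}(W),\tau)$ is selfless if and only if $\omega(q)>1$. In that case $C^*_{r,q}(W)$ has stable rank one and strict comparison with respect to $\tau$.
\end{theorem}

\begin{proof}
A selfless algebra is simple, so the condition is necessary by Theorem \ref{thm:simple}. Suppose that $\omega(q)>1$. Then $\cA$ is simple and unital, and $h$ is positive and non-zero. Hence $1=\sum_ia_iha_i^*$ for finitely many $a_i\in\cA$. Approximating the $a_i$ by elements of $\cH$, we can make the element $f$ of Proposition \ref{prop:creation} as close to $1$ as we wish. So for every $n$ there is an operator $L_n$ with $L_n+L_n^*\in\cH$ and
$$\|L_n^*T_wL_n-\tau(T_w)\|<1/n\qquad\text{whenever }\ell(w)\leq n.$$
Taking $w=e$ shows that the $L_n$ are uniformly bounded. Therefore $L_n^*aL_n\to\tau(a)$ for all $a\in\cA$, and Lemma \ref{lem:ozawa} applies.
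\end{proof}

\end{document}
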